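\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\lsf}{\mathrm{LSF}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
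\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sing}{sing}

\title[Foliating the fattening]{Fattening in Mean Curvature Flow:\\ Foliation by smooth flows via monotone Allen--Cahn families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Daniels-Holgate used the parabolic Allen--Cahn equation to place each point of a fattening level-set flow in the support of an integral Brakke flow. That construction gives no control on the regularity or the multiplicity of the flow at the point. We show that the fattening is in fact foliated by classical flows, away from a set of codimension one. For any compact $M\subset\bR^{n+1}$ with $\cH^n(M)<\infty$, we sweep out the level-set flow of $M$ by a single ordered, connected family of unit-regular integral Brakke flows. All of these flows are smooth with multiplicity one outside a common closed set, every time slice of which has $\cH^n$-measure at most $C(n)\cH^n(M)$. When $\cH^n(M)$ equals the perimeter of the enclosed region, every flow attains $\cH^n\lfloor M$ as its initial measure. The main tool is a monotone quantity for ordered families of Allen--Cahn solutions. An example shows that the theorem fails for fractal initial data.
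\end{abstract}
\maketitle

\section{Introduction}
Let $W(u)=\frac12(1-u^2)^2$ and $f=W'$. As $\eps\to0$, the transition layers of solutions to the parabolic $\eps$-Allen--Cahn equation
\begin{align}\label{AC}
\partial_tu=\Delta u-\frac1{\eps^2}f(u)
\end{align}
move by mean curvature flow, $(\partial_t\mathbf x)^\perp=\mathbf H$. Solutions of \eqref{AC} depend continuously on their initial data for all time. Mean curvature flow can lose this property at a singularity, and the level-set flow $\lsf(M)$, which contains every evolution of $M$, can then acquire an interior. This is called \emph{fattening}.

We use \eqref{AC} to describe how the fat region is filled by flows, and how regular those flows are.

\subsection{Background}
The level-set flow is due to Evans--Spruck \cite{ES1} and Chen--Giga--Goto \cite{CGG}. Ilmanen \cite{IlmanenER} showed that it contains the support of every Brakke flow from $M$. It can fatten even when $M$ is smooth and embedded, by work of Ilmanen--White \cite{IW}; see also Chodosh--Daniels-Holgate--Schulze \cite{CDHS}. The fat region is bounded by the inner and outer flows studied by Hershkovits--White \cite{HW}. In $\bR^3$, Bamler--Kleiner \cite{BK} proved that these two flows have multiplicity one. For conical initial data, Bernstein--Chen--Wang \cite{BCW} constructed flows lying between expanders.

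Evans--Soner--Souganidis \cite{ESS} identified the limit of \eqref{AC} outside the level-set flow. Ilmanen \cite{Ilmanen}, Soner \cite{Soner} and Tonegawa \cite{Tonegawa} showed that the energy measures converge to an integral Brakke flow, whether or not there is fattening.

The closest work to ours is that of Daniels-Holgate \cite{DH}. Given $X_0\in\lsf(M)$, an intermediate value argument in a monotone family of solutions of \eqref{AC} produces a solution vanishing at $X_0$, and in the limit a Brakke flow with $X_0$ in its support \cite[Theorem 1.1]{DH}. There $M$ is the boundary of a bounded open set and satisfies a lower density bound. Unless $M$ is smooth, the initial data are attained only in the sense of sets. Nothing in that theorem prevents the flow from being singular, or of higher multiplicity, at $X_0$ for every choice of $X_0$. Unit-regularity does not help here, since any integral Brakke flow becomes unit-regular when it is doubled.

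In another direction, Evans--Spruck \cite{ES4} proved an $L^1$ estimate for the mean curvature of the level sets of a level-set function. They deduced that almost every level set is a unit-density Brakke flow, and Ullrich--Laux \cite{UL} showed that almost every level set is a BV solution. At most countably many levels fatten, so these results give no information inside a fat level.

\subsection{Results}
We regard $\lsf(M)$ as a subset of $\bR^{n+1}\times(0,\infty)$, and write $E_t$ for the time slices of a space-time set $E$. A \emph{phase} of a Brakke flow $\cM=\{\mu_t\}$ is a union $E$ of components of the complement of $\supp\cM$ such that $|D\chi_{E_t}|\le\mu_t$ for all $t$. The \emph{regularity scale} $r_\cM(X)$ is the largest $r\le\sqrt t$ such that, in the parabolic cylinder of radius $r$ about $X=(x,t)$, the flow is empty or is smooth with multiplicity one and curvature at most $1/r$ (Definition \ref{regscale}).

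\begin{theorem}\label{main}
Let $n\ge1$, let $M\subset\bR^{n+1}$ be compact with $\cH^n(M)<\infty$, and let $\Omega$ be a (possibly empty) union of bounded components of $\bR^{n+1}\setminus M$. There is a compact, connected family $\cF$ of unit-regular integral Brakke flows $\cM=\{\mu_t\}_{t>0}$, each equipped with a phase $E$, with the following properties. Here $C$ depends only on $n$.
\begin{enumerate}
\item \emph{(Sweepout.)} $\lsf(M)=\bigcup_{\cM\in\cF}\supp\cM$. Up to null sets, the phases are totally ordered by inclusion and form an $L^1$-continuous path from the inner evolution of $\Omega$ to the outer evolution of $\Omega\cup M$.
\item \emph{(Regularity.)} Let $r_\cF=\inf_{\cM\in\cF}r_\cM$. For every $t>0$ and $0<r\le\sqrt t/2$,
\begin{align}\label{mainest}
\big|\{x\in\bR^{n+1}:r_\cF(x,t)<r\}\big|\le C\,\cH^n(M)\,r .
\end{align}
In particular, all the flows in $\cF$ are smooth with multiplicity one outside the closed set $S=\{r_\cF=0\}$, and $\cH^n(S_t)\le C\,\cH^n(M)$ for every $t>0$.
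\item \emph{(Foliation.)} Let $X\in\lsf(M)\setminus S$. Every flow in $\cF$ through $X$ is, near $X$, a classical flow with its phase on exactly one side. Any two such flows coincide in a backward parabolic neighbourhood of $X$.
\item \emph{(Initial data.)} Each flow has mass at most $C\,\cH^n(M)$, and $E_t\to\Omega$ in $L^1$ as $t\to0$. If every point of $M$ is a limit both of points of $\Omega$ and of points outside $\Omega\cup M$, then $\supp\mu_t\to M$ in Hausdorff distance. If $\Per(\Omega)=\cH^n(M)$, then $\mu_t\rightharpoonup\cH^n\lfloor M$.
\end{enumerate}
\end{theorem}

When $\lsf(M)$ fattens, $\cF$ contains a continuum of distinct flows. By (2), their singular sets taken all together have no more area than a bounded number of copies of $M$. There is no restriction on the dimension.

\begin{corollary}\label{maincor}
Let $M$ be a smooth, closed, embedded hypersurface and let $t_0>0$. For all $x_0\in\lsf(M)_{t_0}$ outside a closed set of finite $\cH^n$-measure, there is a unit-regular integral Brakke flow with initial measure $\cH^n\lfloor M$ which passes through $(x_0,t_0)$ and is smooth with multiplicity one near that point. In particular, this holds on an open, dense subset of full measure in the interior of $\lsf(M)_{t_0}$.
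\end{corollary}

\begin{remark}
We do not prove that an individual flow has multiplicity one almost everywhere. Sheets of higher multiplicity are only confined to $S$.
\end{remark}

\begin{remark}
Theorem \ref{main} needs no density bound, and $M$ need not be a boundary. On the other hand, \cite[Theorem 1.1]{DH} is also stated for boundaries of dimension $n+\kappa$ with $0<\kappa<1$, which we do not cover. In Section \ref{fractal} we show that Theorem \ref{main} is false for such sets, as is the uniform energy bound on which the argument of \cite{DH} depends in that case.
\end{remark}

The use of a monotone family $u_s$ and the intermediate value theorem is taken from \cite{DH}. Our main new ingredient is that the mass of the measure
\[
\Big(\int\eps\,|\partial_tu_s|\,\partial_su_s\,ds\Big)dx+(\text{energy measures of the two extreme solutions})
\]
does not increase in time (Theorem \ref{monotone}). This is a phase-field counterpart of the $L^1$ estimate of \cite{ES4}. It is invariant under reparametrisation of $s$, so it remains useful when a vanishingly short interval of parameters sweeps out the whole fat region. A calibration argument shows that every $u_s(\cdot,t)$ minimises the energy up to an error given by this one measure. Wherever the measure is small, the whole family is close to a nested family of area-minimising boundaries, and a covering argument gives \eqref{mainest}.

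The calibration is the classical one for a field of extremals, used for the elliptic Allen--Cahn equation by Alberti--Ambrosio--Cabr\'e \cite{AAC}. A calibration shared by all minimisers of one time step also appears in the recent work of De Gennaro--Stuvard \cite{DGS} on flat flows. Volume estimates for the regularity scale of a single flow go back to Cheeger--Haslhofer--Naber \cite{CHN}.

\section{Background and Preliminary results}
Constants $c,C>0$ depend only on $n$ unless we say otherwise. For $X=(x,t)$ let $P(X,r)=B(x,r)\times(t-r^2,t+r^2)$ and $P^-(X,r)=B(x,r)\times(t-r^2,t]$. We write $B_R=B(0,R)$ and
\[
\rho_{y,\tau}(x)=(4\pi\tau)^{-n/2}e^{-|x-y|^2/4\tau}.
\]

\subsection{Weak Mean Curvature Flow}
We use the standard notion of an integral Brakke flow $\cM=\{\mu_t\}$, see \cite{Brakke,IlmanenER}. Replacing $\mu_t$ by its left limit changes it for only countably many $t$, and we always do so. Then $\cM$ is determined by the space-time measure $\mu_t\,dt$, whose support is $\supp\cM$.

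The Gaussian ratio $\Theta_\cM(X,r)=\int\rho_{x,r^2}\,d\mu_{t-r^2}$ is non-decreasing in $r$. Its limit $\Theta_\cM(X)$ as $r\to0$ is at least $1$ on $\supp\cM$. If $\Theta_\cM(X,r)=1$ for all $r>0$, then before time $t$ the flow is a static multiplicity one hyperplane through $x$. The flow is \emph{unit-regular} if it is smooth in a space-time neighbourhood of every point of density one.

\begin{definition}\label{regscale}
For a flow on $(0,\infty)$ and $X=(x,t)$, let $r_\cM(X)$ be the supremum of those $r\in(0,\sqrt t)$ for which $\cM$ is, in $P(X,r)$, a smooth, properly embedded, multiplicity one flow (possibly empty) with $|A|\le1/r$. If there is no such $r$, set $r_\cM(X)=0$.
\end{definition}

\begin{theorem}[Local regularity]\label{localreg}
Let $\cM$ be an integral Brakke flow on $(0,\infty)$ with bounded mass.
\begin{enumerate}
\item \emph{\cite{Brakke,KT,Tonegawa2}} If some tangent flow at $X$ is a static multiplicity one hyperplane for all $t\in\bR$, then $\cM$ is smooth with multiplicity one near $X$.
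\item \emph{\cite{White}} There are $\lambda,c_1\in(0,1)$, depending only on $n$, with the following property. If $\cM$ is unit-regular, $X=(x,t)$, $t>2r^2$, and $\Theta_\cM(Y,r')\le1+\lambda$ for all $Y\in P(X,r)$ and $0<r'\le r$, then $r_\cM(X)\ge c_1r$.
\end{enumerate}
\end{theorem}

Let $M$ be compact and let $\Omega$ be a union of bounded components of its complement. Put $g=\pm\min\{\dist(\cdot,M),1\}$, with the positive sign exactly on $\Omega$. Let $w$ be the viscosity solution of the level-set equation with $w(\cdot,0)=g$, see \cite{ES1,CGG}. For $t>0$ we have $\lsf(M)=\{w=0\}$. The \emph{inner evolution} of $\Omega$ is $\{w>0\}$, and the \emph{outer evolution} of $\Omega\cup M$ is $\{w\ge0\}$. By comparison with spheres, $\{w\geq0\}$ is bounded in space-time, and
\begin{align}\label{spheres}
w(x,t)\text{ has the sign of }g(x)\text{ whenever }\dist(x,M)>\sqrt{2nt}.
\end{align}

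\subsection{Parabolic Allen--Cahn}
The energy density, discrepancy and normalised energy measure of $u$ are
\[
e_\eps(u)=\frac{\eps|\nabla u|^2}2+\frac{W(u)}\eps,\qquad
\xi_\eps(u)=\frac{\eps|\nabla u|^2}2-\frac{W(u)}\eps,\qquad
\mu_\eps[u]=\tfrac34\,e_\eps(u)\,dx .
\]
The normalisation comes from $\int_\bR\sech^4=\frac43$. We call a solution of \eqref{AC} \emph{admissible} if $|u|<1$ and $\xi_\eps(u)\le0$. In particular $|\nabla u|\le1/\eps$.

By \cite[\S\S3--4]{Ilmanen}, the solution starting from $\tanh(d/\eps)$ is admissible when $d$ is smooth, has bounded derivatives, and satisfies $|\nabla d|\le1$. Moreover, for admissible solutions,
\begin{align}\label{huisken}
t\mapsto\int\rho_{y,t'-t}\,d\mu_\eps[u(\cdot,t)]\quad\text{is non-increasing for }t<t'.
\end{align}
Hence the area ratios $r^{-n}\mu_\eps[u(\cdot,t)](B(x,r))$ are at most $Ct^{-n/2}$ times the initial energy.

\begin{theorem}[Brakke flow limits, \cite{Ilmanen,Soner,Tonegawa}]\label{limit}
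Let $u_j$ be admissible solutions with $\eps_j\to0$, defined on time intervals exhausting an open interval $I$. Suppose their area ratios are bounded uniformly on compact subsets of $I$. Then, along a subsequence:
\begin{enumerate}
\item $\mu_{\eps_j}[u_j(\cdot,t)]\rightharpoonup\mu_t$ for all but countably many $t\in I$, where $\cM=\{\mu_t\}$ is an integral Brakke flow;
\item $\xi_{\eps_j}(u_j)\to0$ in $L^1_{\rm loc}(\bR^{n+1}\times I)$;
\item the time slices of $\supp\cM$ are Lebesgue null, and $u_j\to2\chi_E-1$ locally uniformly off $\supp\cM$, where $E$ is a phase of $\cM$.
\end{enumerate}
\end{theorem}
We call such a pair $(\cM,E)$ a \emph{limit flow}.

\begin{theorem}[Level-set limits, \cite{ESS,BSS}]\label{bss}
Let $u_j$ be solutions with $|u_j|\le1$ and $\eps_j\to0$, and let $a\in(-1,1)$. Suppose $u_j(\cdot,0)\to1$ uniformly on $\{g\ge a+\gamma\}$ for each $\gamma>0$. Then $u_j\to1$ locally uniformly on $\{w>a,\ t>0\}$. The symmetric statement holds for $\{g\le a-\gamma\}$, $\{w<a\}$ and the limit $-1$.
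\end{theorem}
In \cite{BSS} the initial datum is independent of $\eps$. The form above follows by comparison with the solutions starting from $\theta(g-a)$, where $\theta\le\frac12$ is smooth and non-decreasing, equals $-1$ on $(-\infty,\gamma]$, and changes sign at its only zero, $2\gamma$.

\begin{lemma}\label{transition}
If $u$ is admissible and $\phi\ge0$ is smooth with compact support in space-time, then
\[
\iint\phi\,e_\eps(u)\le\frac C\eps\iint_{\{u^2<1/2\}}\phi+\frac\eps2\iint W(u)(\partial_t+\Delta)\phi .
\]
\end{lemma}
\begin{proof}
We have $\eps(\Delta-\partial_t)W(u)=8u^2W(u)/\eps+\eps(6u^2-2)|\nabla u|^2$. Where $u^2\ge\frac12$, this is at least $4W/\eps\ge2e_\eps$. Elsewhere it is at least $2e_\eps-C/\eps$. Now integrate against $\phi$.
\end{proof}

Unit-regularity of limit flows is asserted in \cite{DH} without proof. We need it together with a statement about the phase, so we give an argument. For related results see Takasao--Tonegawa \cite{TT} and Nguyen--Wang \cite{NW}.

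\begin{proposition}\label{unitreg}
Let $(\cM,E)$ be a limit flow on $(0,\infty)$ with bounded mass, and suppose $\Theta_\cM(X)=1$. Then, near $X$, the flow is smooth with multiplicity one and $E$ lies on exactly one side of it.
\end{proposition}
\begin{proof}
Take a tangent flow $\cM'=\{\mu'_t\}$ at $X$, together with a limit $E'$ of the rescaled phases. For $t<0$ we have $\mu_t'=\cH^n\lfloor\Pi$ for a hyperplane $\Pi$. By a diagonal argument, $(\cM',E')$ is a limit flow on $\bR$, of solutions $u_j$ say. Comparing with a fixed negative time in \eqref{huisken}, we get
\begin{align}\label{ratioone}
\limsup_j\int\rho_{y_j,\tau_j}\,d\mu_{\eps_j}[u_j(\cdot,t_j-\tau_j)]\le1\quad\text{for all bounded sequences }y_j,\,t_j,\,\tau_j>0 .
\end{align}
The same comparison shows that $\Theta_{\cM'}<1$ off $\Pi\times\bR$, so $\supp\cM'\subset\Pi\times\bR$.

We claim that $E'$ is exactly one side of $\Pi\times\bR$. Given the claim, $\mu'_t\ge\cH^n\lfloor\Pi$ for all $t\in\bR$, and equality holds by \eqref{ratioone}. The proposition then follows from Theorem \ref{localreg}(1).

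Suppose the claim is false, so that $u_j$ tends to the same value on both sides. By Lemma \ref{transition}, the set $\{u_j^2<\frac12\}\cap P((0,-2),1)$ has measure at least $c\eps_j$ for large $j$. By Theorem \ref{limit}(2) and Fubini's theorem, it contains points $Y_j$ with
\[
\eps_j^{-n-2}\iint_{P(Y_j,\eps_j)}|\xi_{\eps_j}(u_j)|\to0 .
\]
Rescale parabolically about $Y_j$ by $\eps_j^{-1}$. A subsequence converges smoothly to an entire solution $U$ of \eqref{AC} with $\eps=1$ and $U(0,0)^2\le\frac12$. By the strong maximum principle and uniqueness, $|U|<1$.

Write $U=\tanh Z$ and $v=1-|\nabla Z|^2$. Then $v\ge0$, $v=0$ on $P(0,1)$, and
\[
(\partial_t-\Delta)Z=2Uv,\qquad(\partial_t-\Delta)v=2|\nabla^2Z|^2-4\nabla Z\cdot\nabla(Uv).
\]
The strong maximum principle gives $v=0$ for $t\le0$. Hence, for $t\le0$, the function $Z$ is affine in $x$ with unit gradient, and is independent of $t$. In particular, there is $R$ such that the average of $U$ over $P^-(0,r)$ has modulus less than $\frac12$ for all $r\ge R$.

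Let $m_j(r)$ be the average of $u_j$ over $P^-(Y_j,r)$. For large $j$ we have $|m_j(R\eps_j)|<\frac12$, while $|m_j(1)|\to1$. Choose $r_j\in[R\eps_j,1]$ with $|m_j(r_j)|=\frac12$. By the choice of $R$, we must have $r_j/\eps_j\to\infty$.

Rescaling about $Y_j$ by $r_j^{-1}$ therefore gives another limit flow. Its support contains the origin, since $u_j(Y_j)^2<\frac12$. Its Gaussian ratios at the origin are at most $1$ by \eqref{ratioone}. So for $t<0$ it is a hyperplane through the origin, and Theorem \ref{limit}(3) shows that $|m_j(r_j)|$ tends to $0$ or $1$ along a subsequence. This is a contradiction.
\end{proof}

\subsection{Sets of finite perimeter}
A \emph{minimiser} is a subset of $\bR^{n+1}$ which minimises perimeter under all compactly supported changes. We allow $\emptyset$ and $\bR^{n+1}$. Minimisers form a compact subset of $L^1_{\rm loc}$. On this set $G\mapsto|D\chi_G|$ is weakly continuous, and area ratios are at most $C$. A \emph{chain} is a non-empty closed set of minimisers which is totally ordered by inclusion.

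\begin{theorem}[Chodosh--Mantoulidis--Schulze, \cite{CMS}]\label{cms}
For a chain $\cG$, the set $\sing\cG=\bigcup_{G\in\cG}\sing\partial G$ is closed and has Hausdorff dimension at most $n-7$. It is empty if $n\le6$.
\end{theorem}
The dimension bound is proved in \cite{CMS} for any family of minimising boundaries with pairwise disjoint supports. The boundaries in a chain are connected \cite{BG}, so distinct ones are disjoint by Simon's maximum principle \cite{Simon}. Closedness follows from the compactness of $\cG$ and Allard's theorem.

\begin{theorem}[Schmidt, \cite{Schmidt}]\label{schmidt}
Let $D$ be a bounded open set with $\cH^n(\partial D)=\Per(D)<\infty$, and let $\gamma>0$. There is a smooth open set $D'\Subset D$ such that $\Per(D')\le\Per(D)+\gamma$ and $D\setminus D'$ lies within distance $\gamma$ of $\partial D$.
\end{theorem}

\section{Calibrations and Energy Estimates}
We attach a measure to each monotone family of solutions, and show that it controls how far the solutions are from minimising the energy. We then construct families for which its mass is bounded in terms of area alone. Finally, we study regions where it is small.

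\subsection{The calibration}
\begin{definition}
A \emph{monotone family} is a family $\{u_s\}_{s\in[-L,L]}$ of admissible solutions on $\bR^{n+1}\times[0,\infty)$, smooth in $(x,t,s)$, with $\partial_su_s>0$ for $t>0$. We also require $1+u_s$ and each of its derivatives to decay exponentially in $x$, locally uniformly in $(t,s)$. Its \emph{defect measure} is
\[
\sigma_t=\tfrac34\,q(\cdot,t)\,dx+\mu_\eps[u_{-L}(\cdot,t)]+\mu_\eps[u_L(\cdot,t)],\qquad q=\int_{-L}^L\eps\,|\partial_tu_s|\,\partial_su_s\,ds .
\]
\end{definition}

\begin{theorem}\label{monotone}
The mass $\sigma_t(\bR^{n+1})$ is non-increasing in $t\in[0,\infty)$.
\end{theorem}
\begin{proof}
Let $p=\partial_tu_s$, $z=\partial_su_s$ and $\cL=\Delta-\eps^{-2}f'(u_s)$. Then
\[
\partial_tp=\cL p,\qquad\partial_tz=\cL z=\partial_sp .
\]
For $\gamma>0$ put $j(p)=\sqrt{p^2+\gamma^2}-\gamma$ and $J(p)=\int_0^pj$. We have $j''\ge0$, $|j-pj'|\le\gamma$ and $|J|\le p^2/2$. Consequently $\partial_tj(p)\le\cL j(p)+C\gamma\eps^{-2}$. Since $z\ge0$ and $\cL$ is symmetric,
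\begin{align*}
\frac d{dt}\int j(p)\,z\,dx&\le\int\big(z\,\cL j(p)+j(p)\,\cL z\big)\,dx+\frac{C\gamma}{\eps^2}\int z\,dx\\
&=2\int j(p)\,\partial_sp\,dx+\frac{C\gamma}{\eps^2}\int z\,dx
=2\,\partial_s\!\int J(p)\,dx+\frac{C\gamma}{\eps^2}\int z\,dx .
\end{align*}
Multiply by $\eps$, integrate over $s\in[-L,L]$ and $t\in[t_1,t_2]$, and let $\gamma\to0$. This gives
\[
\int q(x,t_2)\,dx-\int q(x,t_1)\,dx\le\int_{t_1}^{t_2}\!\!\int\eps\big(|\partial_tu_{-L}|^2+|\partial_tu_L|^2\big)\,dx\,dt .
\]
The right side equals the decrease of $\int\big(e_\eps(u_{-L})+e_\eps(u_L)\big)dx$ between $t_1$ and $t_2$.
\end{proof}

\begin{definition}
Let $\sigma$ be a Radon measure. A function $u:\bR^{n+1}\to[-1,1]$ with $|\nabla u|\le1/\eps$ is \emph{$(\eps,\sigma)$-minimising} if
\[
\mu_\eps[u](B)\le\mu_\eps[v](B)+\sigma(B)
\]
for every open ball $B$ and every Lipschitz function $v$ with $\{v\ne u\}\Subset B$.
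\end{definition}

\begin{proposition}\label{calibration}
In a monotone family, $u_{s_0}(\cdot,t)$ is $(\eps,\sigma_t)$-minimising for every $s_0\in[-L,L]$ and $t>0$.
\end{proposition}
\begin{proof}
We suppress $t$ and write $u(x,s)=u_s(x)$. Given a competitor $v$, let $\bar v=\max\{u_{-L},\min\{v,u_L\}\}$. This is again a competitor, and $e_\eps(\bar v)\le e_\eps(v)+e_\eps(u_{-L})+e_\eps(u_L)$ almost everywhere.

Since $\partial_su>0$, we can write $\bar v(x)=u(x,\varsigma(x))$, where $\varsigma$ is Lipschitz and equals $s_0$ outside a compact subset of $B$. Then $\nabla\bar v=\nabla u+\partial_su\,\nabla\varsigma$, so
\[
e_\eps(\bar v)\ge\big(e_\eps(u_s)+\eps\,\partial_su\,\nabla u\cdot\nabla\varsigma\big)\big|_{s=\varsigma(x)} .
\]
By \eqref{AC}, we have $\partial_se_\eps(u_s)=\Div(\eps\,\partial_su\,\nabla u)-\eps\,\partial_su\,\partial_tu$. Integrating this from $s_0$ to $\varsigma(x)$, we find
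\[
e_\eps(\bar v)-e_\eps(u_{s_0})\ge\Div V-q,\qquad V(x)=\int_{s_0}^{\varsigma(x)}\eps\,\partial_su\,\nabla u\,ds .
\]
The field $V$ is Lipschitz with compact support in $B$. Integration over $B$ completes the proof.
\end{proof}

\subsection{Initial data}
Let $\Omega^-\Subset\Omega^+\subset B_{L-3}$ be smooth open sets, where $\Omega^-$ may be empty. We fill in the region between them behind a moving hyperplane. Fix a unit vector $\be$, let $\Pi_s=\{x\cdot\be=s\}$, and put
\begin{gather*}
\nu_s=\cH^n\lfloor(\partial\Omega^-\cap\{x\cdot\be>s\})+\cH^n\lfloor(\partial\Omega^+\cap\{x\cdot\be<s\}),\\
\omega=\sup_s\cH^n\big(\Pi_s\cap(\overline{\Omega^+}\setminus\Omega^-)\big).
\end{gather*}

\begin{proposition}\label{initial}
For all small $\eps$ there is a monotone family $\{u^\eps_s\}_{s\in[-L,L]}$ such that the following hold as $\eps\to0$.
\begin{enumerate}
\item Uniformly in $s$, we have $u^\eps_s(\cdot,0)\to1$ uniformly on closed subsets of $\Omega^-$, and $u^\eps_s(\cdot,0)\to-1$ uniformly on closed sets disjoint from $\overline{\Omega^+}$.
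\item $u^\eps_L(\cdot,0)\to1$ uniformly on closed subsets of $\Omega^+$, and $u^\eps_{-L}(\cdot,0)\to-1$ uniformly on closed sets disjoint from $\overline{\Omega^-}$.
\item $\int\phi\,d\mu_\eps[u^\eps_s(\cdot,0)]\le\int\phi\,d\nu_s+C\omega+o(1)$, uniformly in $s$ and in $1$-Lipschitz $\phi:\bR^{n+1}\to[0,1]$.
\item $\sigma_0(\bR^{n+1})\le C\big(\Per(\Omega^-)+\Per(\Omega^+)+\omega\big)+o(1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $d^\pm$ be the signed distance to $\partial\Omega^\pm$, positive inside, with $d^-=-\infty$ if $\Omega^-=\emptyset$. Choose $h\in(0,\frac14)$ such that $d^\pm$ is smooth on $\{|d^\pm|<4h\}$ and the two boundaries are more than $6h$ apart.

Take smooth, non-decreasing, $1$-Lipschitz functions $\psi^\pm$ which equal the identity near $0$ and are constant on each side of $[-3h,3h]$. We choose $\psi^-$ with range $[-2h,h]$ and $\psi^+$ with range $[-h,2h]$. Take also a smooth $\vartheta\ge0$ with $|\nabla\vartheta|\le\frac12$ which vanishes on $B_{L-2}$ and differs from $|x|/2$ by a constant near infinity. Set
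\[
a=\psi^-(d^-)-\vartheta,\qquad b=\psi^+(d^+)-\vartheta .
\]
These functions are smooth and $1$-Lipschitz, and $b-a\ge h$. They have the signs of $d^-$ and $d^+$ respectively, and agree with them near their zero sets.

Let $\beta$ be smooth and non-decreasing, with $\beta=0$ on $(-\infty,-1]$ and $\beta(y)+\beta(-y)=1$. For $\eps<h/2$ define
\[
\zeta_s(x)=s-x\cdot\be,\qquad d_s=a+\int_a^b\beta\Big(\frac{\zeta_s-y}\eps\Big)dy,\qquad u^\eps_s(\cdot,0)=\tanh(d_s/\eps).
\]
Thus $d_s\in[a,b]$ is a smoothing of the median of $a$, $\zeta_s$ and $b$. It equals that median outside the two disjoint \emph{creases} $\{|\zeta_s-a|<\eps\}$ and $\{|\zeta_s-b|<\eps\}$. On the creases it is within $\eps$ of $a$ and of $b$ respectively.

Write $\beta_a=\beta((\zeta_s-a)/\eps)$ and $\beta_b=\beta((\zeta_s-b)/\eps)$, so that $0\le\beta_b\le\beta_a\le1$. Then
\[
\nabla d_s=(1-\beta_a)\nabla a+(\beta_a-\beta_b)\nabla\zeta_s+\beta_b\nabla b,\qquad\partial_sd_s=\beta_a-\beta_b .
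\]
Hence $|\nabla d_s|\le1$ and $0\le\partial_sd_s\le1$. Also $|\Delta d_s|\le C/\eps$ once $\eps$ is small.

For each $s$ there is a point of $\bR\be$ at which $\zeta_s=(a+b)/2$, and there $\partial_sd_s=1$. The strong maximum principle therefore gives $\partial_su^\eps_s>0$ for $t>0$. The required decay holds initially because $d_s\le b$, and it persists by linear parabolic theory. So $\{u^\eps_s\}$ is a monotone family. Items (1) and (2) hold because $a\le d_s\le b$ everywhere, while $d_{-L}=a$ and $d_L=b$ on $B_{L-2}$.

For (3), note that $e_\eps\le\eps^{-1}\sech^4(d_s/\eps)$ at $t=0$. Let $\eps_j\to0$ and $s_j\to s$. The energy outside $B_L$ tends to zero. Off $\Pi_s$, the description of $d_s$ shows that any limit of the energy measures is at most $\nu_s$. On $\Pi_s$ we use
\[
\sech^4(d_s/\eps)\le C\sech^4(a/\eps)+C\sech^4(b/\eps)+\sech^4(\zeta_s/\eps)\chi_{\{a\le\zeta_s\le b\}},
\]
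which shows that the limit gives $\Pi_s$ mass at most $C\omega$. If $\phi_j\to\phi$ locally uniformly, then $\liminf\int\phi_j\,d\nu_{s_j}\ge\int\phi\,d\nu_s$ by Fatou's lemma. Item (3) follows by compactness.

For (4), we compute at $t=0$ that
\[
\eps\,|\partial_tu^\eps_s|\,\partial_su^\eps_s=\frac1\eps\sech^4\Big(\frac{d_s}\eps\Big)\Big|\Delta d_s+\frac2\eps\tanh\Big(\frac{d_s}\eps\Big)\big(1-|\nabla d_s|^2\big)\Big|\,\partial_sd_s .
\]
This vanishes off the creases, since there either $\partial_sd_s=0$ or $d_s=\zeta_s$. On the creases it is at most $C\eps^{-2}\big(\sech^4(a/\eps)+\sech^4(b/\eps)\big)$. A fixed $x$ lies in a crease only for a set of $s$ of length at most $4\eps$. Therefore
\[
\int q(x,0)\,dx\le\frac C\eps\int\big(\sech^4(a/\eps)+\sech^4(b/\eps)\big)dx\le C\big(\Per(\Omega^-)+\Per(\Omega^+)\big)+o(1).
\]
The other two terms of $\sigma_0$ are bounded by (3).
\end{proof}

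\subsection{Almost minimisers}
\begin{lemma}\label{compact}
Let $\eps_j,\delta_j\in(0,1)$ tend to zero. Let $u_j$ be $(\eps_j,\sigma_j)$-minimising, where $\sigma_j(B_R)\le\delta_jR^{n+1}$ for all $R\ge1$. Then $\mu_j=\mu_{\eps_j}[u_j]$ satisfies $\mu_j(B_R)\le CR^{n+1}$ for $R\ge1$. Along a subsequence, $u_j\to2\chi_G-1$ in $L^1_{\rm loc}$ and $\mu_j\rightharpoonup|D\chi_G|$ for a minimiser $G$.
\end{lemma}
\begin{proof}
Compare $u_j$ with the function which equals $1$ on $B_R$, equals $u_j$ outside $B_{R+\eps_j}$, and is interpolated by a linear cut-off. This gives $\mu_j(B_R)\le CR^n+\sigma_j(B_{R+1})$. By the Modica--Mortola theorem \cite{Modica}, along a subsequence $u_j\to2\chi_G-1$ for some set $G$, and $\mu_j\rightharpoonup\mu\ge|D\chi_G|$.

Let $G'$ have locally finite perimeter, with $G'\triangle G\Subset B_R$ and $\mu(\partial B_R)=0$. The same theorem gives Lipschitz functions $v_j$ with values in $[-1,1]$ such that, in $B_{R+1}$, we have $v_j\to2\chi_{G'}-1$ in $L^1$ and $\mu'_j=\mu_{\eps_j}[v_j]\rightharpoonup|D\chi_{G'}|$.

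Fix $h\in(0,1)$. The annulus $B_{R+h}\setminus B_R$ contains $\lfloor h/\eps_j\rfloor$ disjoint shells of width $\eps_j$, and on one of them $\int|u_j-v_j|=o(\eps_j)$. Use $v_j$ inside this shell and $u_j$ outside it, and interpolate by a linear cut-off. On the shell, the resulting energy density is at most $C\big(e_{\eps_j}(u_j)+e_{\eps_j}(v_j)+|u_j-v_j|/\eps_j\big)$. Hence
\[
\mu_j(B_R)\le\mu_j'(B_R)+C(\mu_j+\mu'_j)(B_{R+h}\setminus B_R)+o(1).
\]
Letting $j\to\infty$ and then $h\to0$ gives $\mu(B_R)\le|D\chi_{G'}|(B_R)$. So $G$ is a minimiser, and the choice $G'=G$ gives $\mu=|D\chi_G|$.
\end{proof}

When $n\ge7$ the limit may be singular, so we must measure the set on which some member of an ordered family fails to be flat. Put $\alpha=n-\frac12$ and $Q_0=[0,1]^{n+1}$. For $Z\subset Q_0$, let $\mathfrak h(Z)$ be the infimum of $\sum\ell(Q)^\alpha$ over finite covers of $Z$ by closed dyadic subcubes of $Q_0$, where $\ell(Q)$ is the side length. A compact set of dimension less than $\alpha$ has $\mathfrak h=0$. By adding neighbouring cubes, we see that
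\begin{align}\label{nbhd}
\text{if }\mathfrak h(Z)<\gamma,\text{ then some neighbourhood }Z'\text{ of }Z\text{ in }Q_0\text{ has }\mathfrak h(Z')<3^{n+1}\gamma .
\end{align}
Let $\lambda$ be as in Theorem \ref{localreg}. For a collection $\mathcal N$ of measures and $\eta>0$, define
\[
Z_\eta(\mathcal N)=\Big\{x\in Q_0:\int\rho_{y,\tau}\,d\mu\ge1+\lambda\text{ for some }\mu\in\mathcal N,\ |y-x|\le\eta,\ \tau\in[2\eta^2,4\eta^2]\Big\}.
\]
We apply this to collections of sets or functions through their perimeter or energy measures.

\begin{lemma}[Covering Lemma]\label{covering}
There are $\eta,\delta\in(0,\frac12)$, depending only on $n$, with the following property. Suppose $\eps\le\delta$ and $\sigma(B_R)\le\delta R^{n+1}$ for all $R\ge1$. Then every totally ordered collection $\cC$ of $(\eps,\sigma)$-minimising functions satisfies $\mathfrak h(Z_\eta(\cC))<\frac12$.
\end{lemma}
\begin{proof}
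We first find $\eta$ such that $\mathfrak h(Z_\eta(\cG))<\gamma:=\frac12\,3^{-n-1}$ for every chain $\cG$. If there were none, we would have $\eta_j\to0$ and chains $\cG_j$ with $\mathfrak h(Z_{\eta_j}(\cG_j))\ge\gamma$. Since the space of minimisers is compact, we may assume that $\cG_j$ converges in Hausdorff distance to a chain $\cG$.

Let $x$ be a subsequential limit of points of $Z_{\eta_j}(\cG_j)$, with corresponding $G_j\to G\in\cG$, $y_j\to x$ and $\tau_j\to0$. For a minimiser, $\int\rho_{y,\tau}\,d|D\chi_G|$ is non-decreasing in $\tau$. So for each fixed $\tau>0$,
\[
\int\rho_{x,\tau}\,d|D\chi_G|=\lim_j\int\rho_{y_j,\tau}\,d|D\chi_{G_j}|\ge1+\lambda .
\]
Thus $x\in\sing\cG$. It follows that $Z_{\eta_j}(\cG_j)$ eventually lies in any given neighbourhood of $Q_0\cap\sing\cG$. This contradicts Theorem \ref{cms} and \eqref{nbhd}.

Now fix this $\eta$, and suppose there are counterexamples $\cC_j$ with $\delta_j\to0$. Since $L^1_{\rm loc}$ is separable, we may assume that $\cC_j$ converges in the sense of Kuratowski. That is, every subsequential limit of elements $u_j\in\cC_j$ is also a limit of elements along the full sequence. The set of limits is closed and totally ordered. By Lemma \ref{compact}, it corresponds to a chain $\cG$.

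The growth bound in Lemma \ref{compact} lets us pass to the limit in Gaussian integrals. So every subsequential limit of points of $Z_\eta(\cC_j)$ lies in $Z_\eta(\cG)$. By \eqref{nbhd}, $\mathfrak h(Z_\eta(\cC_j))<\frac12$ for large $j$, which is a contradiction.
\end{proof}

\section{The Family of limit flows}
In this section $M$ and $\Omega$ are as in Theorem \ref{main}, and $\Lambda=\cH^n(M)$. At most countably many hyperplanes have positive $\cH^n\lfloor M$-measure. We fix a unit vector $\be$ normal to none of them, and $L$ with $M\subset B_{L-5}$.

\subsection{Construction}
\begin{lemma}\label{approx}
There are smooth open sets $\Omega_k^-\Subset\Omega$ and $\Omega_k^+\supset\Omega\cup M$ such that $\overline{\Omega_k^+}\setminus\Omega_k^-$ lies within distance $1/k$ of $M$, and $\limsup_k\Per(\Omega_k^\pm)\le C\Lambda$. The associated numbers $\omega_k$ tend to zero. If $\Per(\Omega)=\Lambda$, we can also arrange that the associated measures satisfy $\limsup_k\sup_s\nu^k_s(\bR^{n+1})\le\Lambda$.
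\end{lemma}
\begin{proof}
Cover $M$ by finitely many open balls centred on $M$, with radii $r_i<1/(2k)$ and $\sum r_i^n\le C\Lambda+1/k$. Let $O$ be their union. The sets $\Omega\setminus\overline O$ and $\Omega\cup O$ have boundary in $\partial O$, so their perimeters are at most $C\sum r_i^n$. Since $\partial O$ has positive distance from $M$, suitable regular superlevel sets of their mollified indicator functions serve as $\Omega_k^\mp$.

If $s_k\to s$, the slices $\Pi_{s_k}\cap(\overline{\Omega_k^+}\setminus\Omega_k^-)$ eventually lie in any given neighbourhood of the compact $\cH^n$-null set $\Pi_s\cap M$. Hence $\omega_k\to0$.

Suppose now that $\Per(\Omega)=\Lambda$, so that $|D\chi_\Omega|=\cH^n\lfloor M$. Theorem \ref{schmidt} applies both to $\Omega$ and to $B_L\setminus(\Omega\cup M)$. The first application gives $\Omega_k^-$. The second gives $\Omega_k^+$, by taking the complement and discarding the part near and beyond $\partial B_L$. By lower semicontinuity, $\Per(\Omega_k^\pm)\to\Lambda$, and hence $\cH^n\lfloor\partial\Omega_k^\pm\rightharpoonup\cH^n\lfloor M$. If $s_k\to s$, then
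\[
\limsup_k\nu^k_{s_k}(\bR^{n+1})\le\cH^n(M\cap\{x\cdot\be\ge s\})+\cH^n(M\cap\{x\cdot\be\le s\})=\Lambda .\qedhere
\]
\end{proof}

Apply Proposition \ref{initial} to $\Omega_k^\pm$. We choose $\eps_k<1/k$ so small that the resulting family $u^k_s$, with energy measures $\mu^k_{s,t}$ and defect measures $\sigma^k_t$, has the following properties.
\begin{enumerate}
\item[(a)] $|u^k_s(\cdot,0)-\operatorname{sign}g|\le1/k$ on $\{\dist(\cdot,M)\ge2/k\}$, for all $s$.
\item[(b)] The terms $o(1)$ in Proposition \ref{initial}(3) and (4) are at most $1/k$.
\item[(c)] $u^k_{-L}\le-1+1/k$ and $u^k_L\ge1-1/k$ on the compact set $\lsf(M)\cap\{t\ge1/k\}$.
\end{enumerate}
To obtain (c), note that for some $\gamma_k\in(0,1)$ we have $\{g>-\gamma_k\}\subset\Omega_k^+$ and $\{g<\gamma_k\}\cap\overline{\Omega_k^-}=\emptyset$. With $k$ fixed, Proposition \ref{initial}(2) allows us to apply Theorem \ref{bss} at the levels $\mp\gamma_k$.

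Let $\Lambda_k=\Per(\Omega_k^-)+\Per(\Omega_k^+)+\omega_k+1/k$. By (b), the decrease of energy and Theorem \ref{monotone},
\begin{align}\label{bounds}
\mu^k_{s,t}(\bR^{n+1})+\sigma^k_t(\bR^{n+1})\le C\Lambda_k\quad\text{for all }s,t,\qquad\limsup_k\Lambda_k\le C\Lambda .
\end{align}

Consider the pairs $(\mu^k_{s,t}\,dt,\,u^k_s)$, with the weak-$*$ topologies of Radon measures and of $L^\infty$ on $\bR^{n+1}\times(0,\infty)$. They lie in a fixed compact metrisable space. For each $k$ they trace out a continuous curve as $s$ varies. We pass to a subsequence along which these curves converge in Hausdorff distance, and \emph{define $\cF$ to be the limit}. It is compact and connected in this topology. We may also assume that $\cH^n\lfloor(\partial\Omega_k^-\cup\partial\Omega_k^+)$ converges to a measure $\nu$, of mass at most $C\Lambda$.

Each element of $\cF$ is the limit of $u^k_{s_k}$, for some choice of $s_k$, along the \emph{whole} of the chosen sequence. By Theorem \ref{limit}, it has the form $(\mu_t\,dt,\,2\chi_E-1)$ for a limit flow $(\cM,E)$ of mass at most $C\Lambda$. By Proposition \ref{unitreg}, $\cM$ is unit-regular.

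\begin{proposition}\label{sweep}
The family $\cF$ satisfies items (1) and (4) of Theorem \ref{main}. Moreover,
\begin{align}\label{lower}
\int\rho_{x,t}\,d\nu\ge1\quad\text{for every }(x,t)\in\lsf(M).
\end{align}
\end{proposition}
\begin{proof}
Let $(\cM,E)$ be the limit of $u^k_{s_k}$. By (a) and Theorem \ref{bss}, $u^k_{s_k}\to\operatorname{sign}w$ locally uniformly on $\{w\ne0\}$. Together with Lemma \ref{transition}, this gives
\begin{align}\label{sandwich}
\supp\cM\subset\lsf(M),\qquad\{w>0\}\subset E\subset\{w\ge0\}.
\end{align}
Conversely, let $X=(x,t)\in\lsf(M)$. As in \cite{DH}, (c) and the intermediate value theorem give $s_k$ with $u^k_{s_k}(X)=0$ for large $k$. A subsequential limit $\cM$ belongs to $\cF$, and $X\in\supp\cM$ by Theorem \ref{limit}(3). By \eqref{huisken} and (b),
\[
1\le\Theta_\cM(X)\le\limsup_k\int\rho_{x,t}\,d\mu^k_{s_k,0}\le\int\rho_{x,t}\,d\nu .
\]

Any two sequences $s_k$, $s'_k$ are ordered along a subsequence, so any two phases are nested up to a null set. By (c), the choices $s_k=-L$ and $s_k=L$ give the phases $\{w>0\}$ and $\{w\ge0\}$, up to null sets. The space-time volume $|E|$ is continuous on the connected set $\cF$, so it takes every intermediate value. Since $|E\triangle E'|=\big||E|-|E'|\big|$ for nested sets, the phases form an $L^1$-continuous path when parametrised by volume. This proves (1).

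By \eqref{spheres} and \eqref{sandwich}, both $E_t\triangle\Omega$ and $\supp\mu_t$ lie within distance $\sqrt{2nt}$ of $M$. Thus $E_t\to\Omega$ in $L^1$. If an open ball $B$ meets both $\Omega$ and the complement of $\Omega\cup M$, then $\mu_t(B)\ge|D\chi_{E_t}|(B)>0$ for all small $t$. This gives the Hausdorff convergence.

Finally, suppose $\Per(\Omega)=\Lambda$. By (b) and Lemma \ref{approx}, $\mu_t(\bR^{n+1})\le\Lambda$. By lower semicontinuity of perimeter, any weak limit of $\mu_t$ as $t\to0$ is at least $|D\chi_\Omega|=\cH^n\lfloor M$. It therefore equals $\cH^n\lfloor M$.
\end{proof}

\subsection{Regularity}
\begin{proposition}\label{regularity}
The family $\cF$ satisfies \eqref{mainest}.
\end{proposition}
\begin{proof}
Fix $t>0$, and let $\eta,\delta$ be as in Lemma \ref{covering}. Tile $\bR^{n+1}$ by closed cubes of side $\sqrt t$ and subdivide dyadically. Cubes of generation $j\ge0$ have side $\ell_j=2^{-j}\sqrt t$. Put $r_j=\eta\ell_j$ and $t_j=t-3r_j^2>0$.

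\emph{Step 1: the roots.} Call a cube of generation $0$ a \emph{root} if it contains a point $x$ such that $P((x,t),\sqrt t/2)$ meets $\lsf(M)$. Outside the roots, $r_\cF(\cdot,t)\ge\sqrt t/2$.

If $y$ lies in a root, there is $(x',t')\in\lsf(M)$ with $|x'-y|\le C\sqrt t$ and $|t'-t|\le t/4$. Then $\rho_{x',t'}\le C\rho_{y,4t}$, so $\int\rho_{y,4t}\,d\nu\ge c$ by \eqref{lower}. Since $\iint\rho_{y,4t}\,d\nu\,dy\le C\Lambda\sqrt t$, there are at most $C\Lambda\ell_0^{-n}$ roots.

\emph{Step 2: heavy and light cubes.} Fix $m\ge0$, and let $k$ be so large that $\eps_k\le\delta\ell_m$. A cube $Q=x_Q+\ell_jQ_0$ of generation $j<m$ is \emph{heavy} if
\[
\sigma^k_{t_j}(B(x_Q,R\ell_j))>\delta R^{n+1}\ell_j^n\quad\text{for some }R\ge1,
\]
and \emph{light} otherwise. On a heavy cube, the Hardy--Littlewood maximal function of $\sigma^k_{t_j}$ exceeds $c/\ell_j$. By the weak type inequality and \eqref{bounds}, there are at most $C\Lambda_k\ell_j^{-n}$ heavy cubes of generation $j$.

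Suppose $Q$ is light, and rescale it to $Q_0$. This divides $\eps_k$ by $\ell_j$, and divides the energy and defect measures by $\ell_j^n$. By Proposition \ref{calibration}, Lemma \ref{covering} applies to the rescalings of $\{u^k_s(\cdot,t_j)\}_s$. We obtain a finite collection $\mathcal D(Q)$ of non-overlapping dyadic subcubes with $\sum_{Q'\in\mathcal D(Q)}\ell(Q')^\alpha\le\frac12\ell_j^\alpha$, such that each $x\in Q\setminus\bigcup\mathcal D(Q)$ satisfies
\begin{align}\label{good}
\int\rho_{y,\tau}\,d\mu^k_{s,t_j}\le1+\lambda\quad\text{for all }s\in[-L,L],\ |y-x|\le r_j,\ \tau\in[2r_j^2,4r_j^2].
\end{align}

\emph{Step 3: subdivision.} Start with the roots. As long as the collection contains a cube $Q$ of generation less than $m$, replace $Q$ by its $2^{n+1}$ children if it is heavy, and by $\mathcal D(Q)$ if it is light. This process terminates, and no cube is treated twice.

Replacing a light cube does not increase $\sum\ell(Q)^\alpha$. Replacing a heavy cube of generation $j$ increases it by at most $C\ell_j^\alpha$. As $\alpha<n$, the final collection satisfies
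\[
\sum\ell(Q)^\alpha\le C\Lambda\ell_0^{\alpha-n}+C\Lambda_k\sum_{j<m}\ell_j^{\alpha-n}\le C(\Lambda+\Lambda_k)\,\ell_m^{\alpha-n}.
\]
All its cubes have side at most $\ell_m$, so their union $N_k$ has $|N_k|\le C(\Lambda+\Lambda_k)\ell_m$. Every point of a root which is not in $N_k$ satisfies \eqref{good} for some $j<m$.

\emph{Step 4: the limit.} Let $N$ be the set of points lying in $N_k$ for all large $k$. By Fatou's lemma, $|N|\le C\Lambda\ell_m$. Let $x\notin N$ lie in a root. Then there is one $j<m$ for which \eqref{good} holds for infinitely many $k$.

If $Y=(y,t')\in P((x,t),r_j)$, then $t'-t_j\in[2r_j^2,4r_j^2]$. Every $\cM\in\cF$ is a limit along the whole sequence, so \eqref{good} and \eqref{huisken} give $\Theta_\cM(Y,r')\le1+\lambda$ for all $0<r'\le r_j$. By Theorem \ref{localreg}(2), $r_\cF(x,t)\ge c_1r_j\ge c_1\eta\ell_m$.

Thus $|\{r_\cF(\cdot,t)<c_1\eta\ell_m\}|\le C\Lambda\ell_m$ for every $m$. This proves \eqref{mainest} for $r\le c_1\eta\sqrt t$. The remaining values of $r$ are covered by Step 1.
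\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Items (1) and (4) are Proposition \ref{sweep}, and \eqref{mainest} is Proposition \ref{regularity}. By definition, $\{r_\cF>0\}$ is open and $r_\cF(\cdot,t)$ is $1$-Lipschitz. So $S$ is closed in $\{t>0\}$, and the $r$-neighbourhood of $S_t$ has volume at most $C\Lambda r$ for small $r$. It follows that $S_t$ can be covered by $C\Lambda r^{-n}$ balls of radius $2r$. Hence $\cH^n(S_t)\le C\Lambda$, which completes (2).

For (3), let $X\in\lsf(M)\setminus S$. Any flow in $\cF$ through $X$ has density one there. By Proposition \ref{unitreg}, near $X$ it is the smooth boundary of its phase. The phases of two such flows are nested. So, near $X$, the flows are ordered graphs over a common hyperplane which touch at $X$. By the strong maximum principle, they agree in $P^-(X,r)$ for some $r>0$.
\end{proof}

Corollary \ref{maincor} is the case in which $\Omega$ is the region bounded by $M$.

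\section{Examples}
We apply the theorem to the two examples discussed in \cite{DH}, and then examine its hypotheses.

\subsection{The wheel and the figure 8}
Let $M\subset\bR^3$ be one of the smooth surfaces of Ilmanen--White \cite{IW} whose level-set flow fattens. The symmetric flows through the origin constructed in \cite[\S5.1]{DH} are singular, or have higher multiplicity, at the prescribed point. Corollary \ref{maincor} shows that this behaviour can be avoided at almost every point. At each time, every point of the three-dimensional fat region outside a closed set of finite area lies on a smooth multiplicity one sheet of a flow from $\cH^2\lfloor M$. Our flows need not share the symmetries of $M$, because of the choice of $\be$.

Now let $M\subset\bR^2$ be the figure 8, and let $\Omega$ be the union of its two lobes. Then $\Per(\Omega)=\cH^1(M)$. So every point of $\lsf(M)$ lies on a flow with $\mu_t\rightharpoonup\cH^1\lfloor M$, and the monotonicity formula applies from time zero. As explained in \cite[\S5.2]{DH}, this was not available for the flows constructed there.

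\subsection{Sets of dimension $n+\kappa$}\label{fractal}
In \cite{DH}, a \emph{generalised hypersurface} is the boundary $M$ of a bounded open set such that, for some $\kappa\in[0,1)$, the measure $\cH^{n+\kappa}\lfloor M$ is finite and has a uniform lower density bound. Theorem \ref{main} applies to all of these when $\kappa=0$. It does not extend to any $\kappa>0$.

\begin{proposition}
For each $\kappa\in(0,1)$ there is a generalised hypersurface $M=\partial\Omega$ of dimension $n+\kappa$ such that the following hold for $0<t<1/(2n)$.
\begin{enumerate}
\item Every set between $\{w(\cdot,t)>0\}$ and $\{w(\cdot,t)\ge0\}$ has infinite perimeter.
\item The solutions $u^\eps$ of \eqref{AC} starting from $2\chi_\Omega-1$ satisfy $\mu_\eps[u^\eps(\cdot,t)](B_3)\to\infty$ as $\eps\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $K\subset[1,2]$ be the self-similar middle-interval Cantor set of dimension $\kappa$, and let $M=\{|x|\in K\}$. Let $\Omega$ be the set of $x$ for which $|x|$ lies in a gap of odd generation. Then $\partial\Omega=M$, and $M$ is Ahlfors regular of dimension $n+\kappa$.

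The function $w(x,t)$ equals the value of $g$ at radius $\sqrt{|x|^2+2nt}$. So for $t<1/(2n)$, its zero set is null, and it changes sign infinitely often between concentric shells whose radii are bounded below. This proves (1). By Theorem \ref{bss}, $u^\eps(\cdot,t)\to\operatorname{sign}w(\cdot,t)$ almost everywhere. Item (2) now follows from the Modica--Mortola lower bound.
\end{proof}

By (2), the uniform energy bound needed to pass to the limit in \cite{DH} can fail when $\kappa>0$. The estimate in \cite[\S3.3]{DH} is derived for $t\le\eps^2$, and at $t=\eps^2$ it has size $\eps^{-\kappa}$. We do not know whether every point of the level-set flow of such a set lies on some integral Brakke flow on $(0,\infty)$ supported in $\lsf(M)$.

Finally, Hausdorff convergence to $M$ needs a hypothesis such as the one in Theorem \ref{main}(4), even when $\kappa=0$. Let $\Omega$ be an open ball with a closed flat $n$-disc removed from its interior, and let $M=\partial\Omega$. The disc is enclosed by convex hypersurfaces of arbitrarily short lifespan. It therefore disappears from $\lsf(M)$ instantly, and no flow supported in $\lsf(M)$ converges to $M$ in Hausdorff distance.

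\end{document}
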